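\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Integrated random walks and convex regression]{Excursions of integrated random walks and the limit law of convex regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invelope of integrated Brownian motion with a quartic drift, the process which gives the local limit law in convex regression and in log-concave density estimation. We prove that its points of contact are isolated, as conjectured by Groeneboom, Jongbloed and Wellner, and we find its law. It is described by a Markov renewal process whose kernel is explicit up to the positive solution of one linear integral equation. The proof goes through exit times of integrated random walks. The area under an excursion of such a walk turns out to be governed by the first Painlev\'e equation, which replaces the Airy equation of monotone estimation.
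\end{abstract}

\keywords{Integrated random walk, exit time, convex regression, invelope, Painlev\'e equation}
\subjclass{Primary 60G50; Secondary 60J65, 62G08, 34M55}
\maketitle

\section{Introduction, main results and discussion}

\subsection{Background and motivation}
Let $X_1,X_2,\ldots$ be independent copies of a centred random variable with unit variance. Given $z=(x,y)$, put
$$
S_n=y+X_1+\ldots+X_n,\qquad S_n^{(2)}=x+S_1+\ldots+S_n,\qquad Z_n=(S_n^{(2)},S_n)
$$
and
$$
\tau:=\min\{n\ge1:S^{(2)}_n\le0\}.
$$
The tail of $\tau$ has order $n^{-1/4}$. This was shown by Sinai \cite{Sin92} for the simple random walk and by Dembo, Ding and Gao \cite{DDG13} in general. Vysotsky \cite{Vys14} found exact asymptotics for special classes of walks. Denisov and Wachtel \cite[Theorem 1]{DW15} proved that if a moment of order greater than two is finite then, for every $z\in(0,\infty)^2$,
\begin{equation}\label{DW1}
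\PP_z(\tau>n)\sim V(z)n^{-1/4},\qquad V(z)>0,
\end{equation}
and
\begin{equation}\label{DW2}
\PP_z\left(\big(n^{-3/2}S_n^{(2)},n^{-1/2}S_n\big)\in\cdot\,\Big|\,\tau>n\right)\to\mu\quad\text{weakly},
\end{equation}
where $\mu$ is a law on $(0,\infty)\times\RR$ which does not depend on $z$. Functional versions are due to B\"ar, Duraj and Wachtel \cite{BDW23}.

The function $V$ is built from the harmonic function of killed integrated Brownian motion. Groeneboom, Jongbloed and Wellner \cite{GJW99} computed the latter on the way to a statistical goal, the limit distribution of estimators of a convex function. This distribution is the subject of the present paper.

Let $W$ be a two-sided Brownian motion and
$$
Y(t):=\int_0^tW(u)\,du+\frac{t^4}{24}.
$$
By Theorem 2.1 of \cite{GJW01a}, there is an almost surely unique random function $H$ such that
\begin{equation}\label{invelope}
H\ge Y,\qquad H''\text{ exists and is convex},\qquad\int_\RR(H-Y)\,dH'''=0.
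\end{equation}
It is called the \emph{invelope} of $Y$. Set
$$
D(t):=H''(t)-t^2/2.
$$
(The drift in \cite{GJW01a} is $t^4$. By Brownian scaling, the pair $(H''(0),H'''(0))$ of that paper has the law of $(24^{1/5}D(0),24^{3/5}D'(0))$.)

Suppose that a convex function $f$ is observed at $n$ equidistant points of $[0,1]$ with independent errors of unit variance, and let $\hat f_n$ be the convex least squares fit. If $f''(x)>0$ then, under standard regularity conditions,
$$
\left(n^{2/5}\,\frac{\hat f_n(x)-f(x)}{f''(x)^{1/5}},\ n^{1/5}\,\frac{\hat f_n'(x)-f'(x)}{f''(x)^{3/5}}\right)\Rightarrow(D(0),D'(0)),
$$
see \cite{GJW01b}. The same limit appears for convex densities \cite{GJW01b} and for the log-concave maximum likelihood estimator \cite{BRW09}.

For monotone functions the corresponding limit is Chernoff's distribution \cite{Che64}. Groeneboom \cite{Gro89} described the whole limit process in that case as a Markov jump process, with a kernel given by Airy functions. For the invelope two basic problems were left open in \cite{GJW01a}: to prove that the points where $H$ touches $Y$ are isolated, and to find the distribution of $(H''(0),H'''(0))$. As far as we know both have remained open, and in applications the distribution is simulated, see \cite{DHS23}. The monotone theory rests on a switching relation, which turns the estimator into the location of a maximum. No such relation is available for convex functions.

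We solve both problems by returning to the integrated random walk. The twice summed residuals of a convex fit form a chain of positive excursions of such a walk. Relations \eqref{DW1} and \eqref{DW2} show that these excursions decouple in the limit.

\subsection{Main result}
Define $\omega_0=-1/2$ and
\begin{equation}\label{omega}
\omega_j=2(5j-4)(5j-6)\omega_{j-1}+\sum_{i=1}^{j-1}\omega_i\omega_{j-i},\qquad j\ge1,
\end{equation}
so that $\omega_1=1$, $\omega_2=49$, $\omega_3=9800$. Put
\begin{equation}\label{rho}
\rho(l):=2\sqrt2\sum_{j=0}^\infty\frac{\omega_j}{(-96\sqrt2)^{j}}\,\frac{l^{(5j-1)/2}}{\Gamma\left(\frac{5j-1}2\right)},\qquad l>0.
\end{equation}
By Theorem \ref{T.area} below, the series converges and $0<\rho(l)\le(2\pi l)^{-1/2}$.

Where $H''$ is linear one has $D''=-1$. On such an interval the pair $(D,D')$ follows the flow
$$
\Phi_l(x,p):=\left(x+pl-l^2/2,\ p-l\right).
$$
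We also set
$$
e_l(x,p):=\exp\left\{-\frac12\int_0^l\left(x+pt-t^2/2\right)^2dt\right\}
$$
and
$$
T(l):=\begin{pmatrix}l/3&1\\ l^2/12&l/3\end{pmatrix},\qquad
\Sigma:=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Let $\mathcal H$ be the space of functions $f:\RR^2\to\mathbb C^2$ with $\iint|f(x,p)|^2e^{2p}\,dx\,dp<\infty$. Consider on $\mathcal H$ the operator
\begin{equation}\label{K}
Kf(x,p):=\int_p^\infty dq\int_0^\infty\rho(l)\,e_l(x,q)\,T(l)\,f(\Phi_l(x,q))\,dl.
\end{equation}

We call a continuous function \emph{admissible} if its second derivative equals $-1$ outside a locally finite set of \emph{knots}, and its first derivative has a strictly positive jump at each knot. The intervals between consecutive knots are called \emph{gaps}. On a gap the function is determined by its values at the two ends.

\begin{theorem}\label{T.main}
{\rm (i)} The equation $K\Psi=\Psi$ has a solution $\Psi=(\Psi_1,\Psi_2)^\top\in\mathcal H$ with almost everywhere positive components, and every solution in $\mathcal H$ is a multiple of it. If $f\in\mathcal H$ is non-negative and $f\ne0$, then $K^nf$ converges geometrically fast to a positive multiple of $\Psi$.

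{\rm (ii)} With probability one $D$ is admissible and its set of knots is $\{t:H(t)=Y(t)\}$. In particular, the points of contact are isolated.

{\rm (iii)} For every $n\ge1$, the mean measure of the blocks of $n+1$ consecutive knots $t_0<\ldots<t_n$, taken with the values $x_i=D(t_i)$, has Lebesgue density
\begin{align}\label{main}
\frac1{\mathcal N}\,&\Psi\big(x_0,-D'(t_0+)\big)^\top\,\Sigma\,T(l_1)\cdots T(l_n)\,\Psi\big(x_n,D'(t_n-)\big)\\
\nonumber
&\times\prod_{i=1}^n\frac{\rho(l_i)}{l_i}\ \exp\left\{-\frac12\int_{t_0}^{t_n}D^2(t)\,dt\right\}\prod_{i=1}^{n-1}{\rm 1}\{D'(t_i+)>D'(t_i-)\}.
\end{align}
Here $l_i=t_i-t_{i-1}$, the function $D$ interpolates the points $(t_i,x_i)$ with $D''=-1$, and
$$
\mathcal N=\iint_{\RR^2}\int_0^\infty l\rho(l)\,e_l(x,q)\,\Psi(x,-q)^\top\Sigma\,T(l)\,\Psi(\Phi_l(x,q))\,dl\,dx\,dq.
$$
\end{theorem}

Formula \eqref{main} determines the law of the process $D$. It can be read as a Markov renewal description. Expanding the matrix product attaches a label $\iota\in\{1,2\}$ to every knot. Suppose that a knot has value $x$, left slope $p$ and label $\iota$. Given this and the past, the right slope $q$, the length $l$ of the next gap and the next label $\iota'$ have density
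\begin{equation}\label{kernel}
{\rm 1}\{q>p\}\,\rho(l)\,e_l(x,q)\,T_{\iota\iota'}(l)\,\frac{\Psi_{\iota'}(\Phi_l(x,q))}{\Psi_\iota(x,p)}.
\end{equation}

\begin{corollary}\label{C.density}
{\rm (i)} The vector $(D(0),D'(0))$ has density
\begin{align*}
\frac1{\mathcal N}\int_0^\infty\!\!\int_0^\infty&\rho(a+b)\,e_a(x,-p)\,e_b(x,p)\\
&\times\Psi(\Phi_a(x,-p))^\top\Sigma\,T(a+b)\,\Psi(\Phi_b(x,p))\,da\,db.
\end{align*}
Without the integration this is the joint density of $(D(0),D'(0))$ and the distances $a,b$ from the origin to the nearest knots on the left and on the right.

{\rm (ii)} There exist $\nu,\sigma\in(0,\infty)$ such that the number $n(t)$ of knots in $[0,t]$ satisfies
$$
\frac{n(t)-\nu t}{\sigma\sqrt t}\Rightarrow N(0,1)\quad\text{as }t\to\infty.
$$
\end{corollary}

\subsection{The area under an excursion}
The function $\rho$ comes from the following limit theorem. Let $B^\circ$ be a Brownian bridge on $[0,1]$ and put
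$$
\Xi(t):=\int_0^tB^\circ_u\,du-t\int_0^1B^\circ_u\,du,\qquad A:=\int_0^1\Xi(t)\,dt-\min_{[0,1]}\Xi.
$$

\begin{theorem}\label{T.area}
Assume that the steps are standard normal and fix $a,b>0$. Under $\PP_{(a,a)}(\,\cdot\,|\,\tau=n,Z_n=(0,-b))$ the variables $n^{-5/2}\sum_{j=0}^nS_j^{(2)}$ converge weakly to $A$. The moments of $A$ are
\begin{equation}\label{moments}
\EE A^j=\frac{4\sqrt\pi\,j!\,\omega_j}{(96\sqrt2)^j\,\Gamma\left(\frac{5j-1}2\right)},\qquad j\ge0,
\end{equation}
and
\begin{equation}\label{rhoA}
\rho(l)=\frac1{\sqrt{2\pi l}}\,\EE\exp\{-l^{5/2}A\}.
\end{equation}
Moreover, $\int_0^\infty e^{-sl}\rho(l)\,dl=g'(s)$ for $\operatorname{Re}s>0$, where
$$
g(s):=\sqrt{2s}+\int_0^\infty e^{-sl}\,\frac{1-\EE\exp\{-l^{5/2}A\}}{\sqrt{2\pi}\,l^{3/2}}\,dl
$$
solves the first Painlev\'e equation
\begin{equation}\label{PI}
g''=12s-6g^2.
\end{equation}
\end{theorem}

The substitution $g(s)=-12^{2/5}y(12^{1/5}s)$ gives the usual form $y''=6y^2-x$. The absence of poles in the right half-plane and the square root growth there are the behaviour of Boutroux's tritronqu\'ee solution, see \cite{JK01}.

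Theorem \ref{T.area} is the counterpart of the Airy formulas of Darling \cite{Dar83} and Louchard \cite{Lou84} for the Brownian excursion $\mathbf e$. The numbers $\omega_j$ occur in the work of Janson \cite{Jan03} on the Wiener index of random trees, see also \cite{CJ04}. Comparison of \eqref{moments} with the moments found there shows that $3A$ has the law of $\iint_{0<s<t<1}\min_{[s,t]}\mathbf e\,ds\,dt$.

\subsection{Organisation of the paper}
Section \ref{S.weight} deals with a periodic integrated Gaussian walk which is pinned to zero at finitely many points, is positive elsewhere, and is penalised by its area. Without the penalty, weights of this kind occur in the wetting model of Caravenna and Deuschel \cite{CD08}. We cut each excursion into three parts and reverse the last one, as is usual for conditioned local limit theorems \cite{DW15,BDW23}. This shows that the weight factorises in the limit. The factor is identified by a cyclic shift in the spirit of Vervaat \cite{Ver79}. An integration by parts then gives a closed equation for it. For the Brownian excursion, an integration by parts with a boundary term of this type is due to Zambotti \cite{Zam02}.

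In Section \ref{S.circle} we find the exact law of a convex regression on a circle. We start from the classical decomposition of a Gaussian projection according to the faces of a polyhedron, compare \cite{MW00}. The weight of a face is the quantity studied in Section \ref{S.weight}.

In Section \ref{S.line} the length of the circle tends to infinity. The law on the circle is expressed by traces of powers of $K$. Since it has total mass one, the leading eigenvalue of $K$ equals one. The limit satisfies \eqref{invelope} and is therefore the invelope.

\subsection{Conclusion}
The description above is parallel to the one in \cite{Gro89}, with one difference. In the monotone case the eigenfunction has an explicit Fourier transform. We have no closed form for $\Psi$: it is specified by the equation $K\Psi=\Psi$ and can be computed by iteration. The Gaussian steps are only a tool for reaching the invelope, and they put no restriction on the models to which Theorem \ref{T.main} applies. It would be interesting to have a pathwise explanation of the identity between $A$ and Janson's functional.

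\section{Construction of the excursion weight}\label{S.weight}
From now on the steps are standard normal, with density $\varphi$. We write $\Delta v_j=v_{j+1}-2v_j+v_{j-1}$, and $C$ denotes constants which may change from line to line. In this section we take \eqref{rhoA} as the definition of $\rho$. The expansion \eqref{rho} is proved at the end.

\begin{lemma}\label{L.bounds}
For all $a>0$ and $n\ge1$,
\begin{equation}\label{b1}
\PP_{(a,a)}(\tau>n)\le Ce^{Ca}n^{-1/4}.
\end{equation}
For every $z\in(0,\infty)^2$ there exists $C_z$ such that
\begin{equation}\label{b2}
\EE_z\big[S^{(2)}_j;\tau>n\big]\le C_z(j+1)n^{1/4},\qquad0\le j\le n.
\end{equation}
\end{lemma}
\begin{proof}
The probability $\PP_z(\tau>n)$ is non-decreasing in both coordinates of $z$. If the walk starts at $(1,1)$ and its first $\lceil a\rceil$ steps exceed one, then it stays positive and both coordinates become at least $a$. Hence
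$$
\PP_{(1,1)}(\tau>n)\ge\PP(X_1>1)^{\lceil a\rceil}\,\PP_{(a,a)}(\tau>n),
$$
and \eqref{b1} follows from \eqref{DW1}.

Put $O_i=\max_{2^i\le j<2^{i+1}}|S_j-S_{2^i-1}|$. This variable is independent of $\{\tau>2^i-1\}$, and $\EE O_i^2\le4\cdot2^i$. For $2^i\le n$ the Cauchy--Schwarz inequality and \eqref{DW1} give
$$
\EE_z[O_i;\tau>n]\le\big(\EE O_i^2\,\PP_z(\tau>2^i-1)\,\PP_z(\tau>n)\big)^{1/2}\le C_z2^{3i/8}n^{-1/8}.
$$
Summation over $i$ yields $\EE_z[\max_{j\le n}|S_j|;\tau>n]\le C_zn^{1/4}$, which implies \eqref{b2}.
\end{proof}

Let $\kappa\ge0$ and $m\ge2$. Put $v_0=v_m=0$ and consider on $(0,\infty)^{m-1}$ the measure
\begin{equation}\label{exc}
\prod_{j=1}^{m-1}\varphi(\Delta v_j)e^{-\kappa v_j}\,dv_j.
\end{equation}
Let $Q_m(da,db)$ be its image under $v\mapsto(v_1,v_{m-1})$, and let $Q_1$ be the unit mass at $(0,0)$. The operator $-\Delta$ on $m-1$ consecutive sites with zero boundary values has determinant $m$. So $Q_m$ has mass at most one.

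For $m\ge3$ the measure $Q_m$ has a density. Take $r\ge0$ with $m-2r\ge3$. We read $v_1,\ldots,v_{r+1}$ as an integrated walk $Z$ started at $(a,a)$, and $v_{m-1},\ldots,v_{m-r-1}$ as an independent integrated walk $\tilde Z$ started at $(b,b)$. Then the density is
\begin{equation}\label{three}
Q_m(a,b)=\EE\Big[e^{-\kappa\sum_{j=0}^r(S^{(2)}_j+\tilde S^{(2)}_j)}\,\Theta(Z_r,\tilde Z_r);\ \tau>r,\ \tilde\tau>r\Big].
\end{equation}
Here $\Theta(z,(x',y'))$ is a product of two factors. The first is the density of $Z_{m-2r-1}$ under $\PP_z$ at the point $(x'-y',-y')$. The second is the mean of $\prod_{j=r+2}^{m-r-2}e^{-\kappa v_j}{\rm 1}\{v_j>0\}$ under the corresponding Gaussian bridge. In particular, $\Theta\le C(m-2r)^{-2}$. Taking $r=[m/3]$ and using \eqref{b1}, we get
\begin{equation}\label{Qbound}
Q_m(a,b)\le Ce^{C(a+b)}m^{-5/2},\qquad m\ge9.
\end{equation}

For $\eta\in(0,1/3)$ and $\delta>0$ let $Q_m^{\eta,\delta}$ be the part of $Q_m$ which comes from the paths with $\min_{\eta m\le j\le(1-\eta)m}v_j\le\delta m^{3/2}$. Write $V_a=V(a,a)$.

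\begin{lemma}\label{L.local}
There exist functions $\Lambda(\theta)$ and $c(\eta,\delta)$ with the following properties. If $m\to\infty$ and $\kappa m^{5/2}\to\theta\in[0,\infty)$ then, for all $a,b>0$,
\begin{gather}
\label{Qlim}
m^{5/2}Q_m(a,b)\to V_aV_b\,\Lambda(\theta),\\
\label{Qtouch}
\limsup m^{5/2}Q^{\eta,\delta}_m(a,b)\le V_aV_b\,c(\eta,\delta).
\end{gather}
For every fixed $\eta$ one has $c(\eta,\delta)\to0$ as $\delta\to0$.
\end{lemma}
\begin{proof}
Take $r=[\eta m]$, and let $\bar Q_m$ be the right-hand side of \eqref{three} without the exponential factor in front of $\Theta$. To compare it with $Q_m$ we use $1-e^{-u}\le u$, split the path at distance $[m/3]$ from both ends, and apply \eqref{DW1} and \eqref{b2}. For large $m$ this gives
\begin{equation}\label{err}
0\le\bar Q_m(a,b)-Q_m(a,b)\le C_{a,b}\,m^{-2}\,\kappa r^2m^{1/4}\,m^{-1/4}\le C_{a,b,\theta}\,\eta^2m^{-5/2}.
\end{equation}

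Rescale time by $m$ and the two coordinates by $m^{3/2}$ and $m^{1/2}$. Suppose that the rescaled arguments of $\Theta$ converge to points with positive first coordinates. The Gaussian density in $\Theta$, multiplied by $m^2$, then converges. The bridge is obtained from the free walk by linear regression on its end point. Hence it converges weakly, in the uniform norm, to a bridge of integrated Brownian motion.

The limiting bridge has $C^1$ paths and is positive at both ends. Inside the interval its one-dimensional densities are locally bounded. By Bulinskaya's lemma \cite[Chapter 1]{AW09}, such a process almost surely has no zero at which its derivative vanishes. So its minimum is almost surely different from zero, and the second factor of $\Theta$ converges as well.

Since $m^2\Theta$ is bounded, \eqref{DW1} and \eqref{DW2} now imply that
$$
m^{5/2}\bar Q_m(a,b)\to V_aV_b\,\Lambda_\eta(\theta),
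$$
where $\Lambda_\eta(\theta)$ does not depend on $a$ and $b$. By \eqref{err}, all limit points of $m^{5/2}Q_m(a,b)$ lie within $O(\eta^2)$ of this number. Letting $\eta\to0$, we see that $\Lambda=\lim\Lambda_\eta$ exists and that \eqref{Qlim} holds.

For \eqref{Qtouch} we repeat the argument with $r=[\eta m/2]$ and $\kappa=0$. The upper limit of the second factor of $\Theta$ is now at most the probability that the minimum of the limiting bridge lies in $[0,\delta]$. This probability vanishes as $\delta\to0$, and dominated convergence completes the proof.
\end{proof}

We now pass to the cycle $\ZZ_N$, $N\ge3$. Let $I\subset\ZZ_N$ consist of $n\ge1$ points, with successive distances $m_1,\ldots,m_n$. Define
\begin{equation}\label{Z}
\mathcal Z(I):=(2\pi)^{-N/2}\int\exp\Big\{-\frac12|\Delta v|^2-\kappa\sum_jv_j\Big\}\prod_{j\notin I}dv_j,
\end{equation}
where $v=0$ on $I$ and the integral is over $v_j>0$, $j\notin I$. For $i\in I$ let $\chi_i$ be the hat function: it equals one at $i$, vanishes at the other points of $I$, and satisfies $\Delta\chi_i=0$ outside $I$. Let $M_I$ be the Gram matrix of these vectors.

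\begin{lemma}\label{L.jacobian}
The $N\times N$ matrix with columns $\chi_i$, $i\in I$, and $-\Delta{\rm 1}_{\{j\}}$, $j\notin I$, has determinant $\pm m_1\cdots m_n\det M_I$.
\end{lemma}
\begin{proof}
The matrix with columns $\chi_i$, $i\in I$, and ${\rm 1}_{\{j\}}$, $j\notin I$, has determinant $\pm1$. Multiply our matrix on the left by its transpose. Since $\chi_i$ is orthogonal to $\Delta{\rm 1}_{\{j\}}$ for $j\notin I$, the product is block triangular. Its diagonal blocks are $M_I$ and the restriction of $-\Delta$ to the complement of $I$. The latter has determinant $m_1\cdots m_n$.
\end{proof}

\begin{lemma}\label{L.factor}
For all $N$, $I$ and $\kappa$,
\begin{equation}\label{Zbound}
\mathcal Z(I)\le C^n\prod_{i=1}^nm_i^{-5/2}.
\end{equation}
If $n$ is fixed, $\kappa=\eps^{5/2}$, $\eps\to0$ and $\eps m_i\to l_i>0$, then
\begin{equation}\label{Zlim}
\eps^{-5n/2}\mathcal Z(I)\to\prod_{i=1}^n\frac{\rho(l_i)}{l_i^2}.
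\end{equation}
Furthermore, $\Lambda(\theta)=\Lambda(0)\EE e^{-\theta A}$ and $\Lambda(0)>0$.
\end{lemma}
\begin{proof}
For $j\in I$ one has $\Delta v_j=v_{j-1}+v_{j+1}$. Therefore, with $a_{n+1}=a_1$,
$$
\mathcal Z(I)=\int\prod_{i=1}^n\varphi(b_i+a_{i+1})\,Q_{m_i}(da_i,db_i).
$$
Note that $\varphi(a+b)\le e^{-(a^2+b^2)/2}$ for $a,b\ge0$. Thus \eqref{Zbound} follows from \eqref{Qbound} and, for $m_i<9$, from the bound on the total mass. The same estimates justify dominated convergence in \eqref{Qlim}. If $m_i\to\infty$ and $\kappa m_i^{5/2}\to\theta_i$, we obtain
\begin{equation}\label{Zlim0}
\mathcal Z(I)\prod_{i=1}^nm_i^{5/2}\to\prod_{i=1}^n\gamma\Lambda(\theta_i),\qquad\gamma:=\int_0^\infty\!\!\int_0^\infty V_aV_b\,\varphi(a+b)\,da\,db<\infty.
\end{equation}

To identify $\gamma\Lambda$ we take $I=\{0\}$. Let $\xi$ be a standard normal vector in $\RR^N$, and write it as $\xi=\bar\xi{\rm 1}-\Delta v$ with $v_0=0$. By Lemma \ref{L.jacobian} the map $(\bar\xi,v)\mapsto\xi$ has Jacobian $N^2$. Integrating out $\bar\xi$, we find that $v$ has density
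$$
\sqrt{2\pi}\,N^{3/2}(2\pi)^{-N/2}e^{-|\Delta v|^2/2}.
$$
The variable $A_N:=\sum_j(v_j-\min v)$ is invariant under cyclic shifts of $\xi$. Hence the location of the minimum of $v$ is uniform and independent of $A_N$. Consequently, for every $F\ge0$,
\begin{equation}\label{vervaat}
(2\pi)^{-N/2}\int_{(0,\infty)^{N-1}}F\Big(\sum_jv_j\Big)e^{-|\Delta v|^2/2}\,dv=\frac{\EE F(A_N)}{\sqrt{2\pi}\,N^{5/2}}.
\end{equation}
By Donsker's theorem $N^{-3/2}v_{[Nt]}\Rightarrow\Xi(t)$, and so $N^{-5/2}A_N\Rightarrow A$. Comparing \eqref{vervaat} with \eqref{Zlim0}, we get $\gamma\Lambda(\theta)=(2\pi)^{-1/2}\EE e^{-\theta A}$. The remaining claims follow from this and \eqref{rhoA}.
\end{proof}

\begin{lemma}\label{L.conv}
For every $l>0$,
\begin{equation}\label{conv}
\int_0^l\rho(t)\rho(l-t)\,dt=\frac1{\sqrt{2\pi}}\,\EE\left[\left(24A+\frac{l^{5/2}}{30}\right)e^{-l^{5/2}A}\right].
\end{equation}
\end{lemma}
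\begin{proof}
Let $\eps=l/N$ and $\kappa=\eps^{5/2}$. The quartic polynomial
$$
w_j=j(N-j)\big(j(N-j)+2\big)
$$
satisfies $w_0=w_N=0$, $w_{-1}=w_{N-1}$ and $w_{N+1}=w_1$. Regarding $w$ as a function on $\ZZ_N$, we thus have $\Delta^2w_j=24$ for all $j\ne0$. So, on the subspace $v_0=0$, the derivative of $\frac12|\Delta v|^2+\kappa\sum v_j$ in the direction $w$ equals $24\sum v_j+\kappa\sum w_j$.

Now differentiate the integrand of $\mathcal Z(\{0\})$ in the direction $w$ and integrate over the orthant. The face $v_j=0$ gives the boundary term $-w_j\mathcal Z(\{0,j\})$. In view of \eqref{vervaat},
$$
\sum_{j=1}^{N-1}w_j\mathcal Z(\{0,j\})=\frac1{\sqrt{2\pi}\,N^{5/2}}\,\EE\Big[\Big(24A_N+\kappa\sum_jw_j\Big)e^{-\kappa A_N}\Big].
$$
Since $\sum w_j\sim N^5/30$, the right-hand side converges to that of \eqref{conv}. If $\eps j\to t\in(0,l)$ then, by \eqref{Zlim}, the $j$th term on the left is equivalent to $\eps\rho(t)\rho(l-t)$. By \eqref{Zbound} it never exceeds $C(j(N-j))^{-1/2}$. Hence the sum converges to the integral in \eqref{conv}.
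\end{proof}

\begin{proof}[Proof of Theorem \ref{T.area}]
The conditional Laplace transform of the rescaled area is the ratio of the values of $Q_{n+1}(a,b)$ for $\kappa=\theta n^{-5/2}$ and for $\kappa=0$. By Lemmas \ref{L.local} and \ref{L.factor} it tends to $\EE e^{-\theta A}$.

Since $A\le4\max|B^\circ|$, this transform is entire. Therefore
\begin{equation}\label{beta}
\rho(l)=\sum_{j=0}^\infty\beta_j\frac{l^{(5j-1)/2}}{\Gamma\left(\frac{5j+1}2\right)},\qquad
\beta_j:=\frac{(-1)^j\,\Gamma\left(\frac{5j+1}2\right)\EE A^j}{\sqrt{2\pi}\,j!},
\end{equation}
and the series converges absolutely. Put $u=5n/2$ and $\beta_{-1}=0$. Comparing the coefficients of $l^u$ in \eqref{conv}, we obtain
\begin{equation}\label{rec}
\sum_{i+j=n}\beta_i\beta_j=\frac{u(u-1)(u-2)}{30}\beta_{n-1}-\frac{24(n+1)}{(u+1)(u+2)}\beta_{n+1},\qquad n\ge0.
\end{equation}
Together with $\beta_0=1/\sqrt2$ these equations determine the sequence.

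We next exhibit a solution of \eqref{rec}. Consider the formal series
$$
\hat g(s)=\sum_{j\ge0}\alpha_js^{(1-5j)/2},\qquad\alpha_j:=-2\sqrt2\,\omega_j(-96\sqrt2)^{-j}.
$$
We have $\alpha_0=\sqrt2$, and \eqref{omega} can be rewritten as
$$
\sum_{i=0}^j\alpha_i\alpha_{j-i}+\frac{(5j-4)(5j-6)}{24}\alpha_{j-1}=0,\qquad j\ge1.
$$
This means that $\hat g$ solves \eqref{PI}. It follows that $\hat P:=s\hat g-\hat g^3/6-(\hat g')^2/24$ has derivative $\hat g$. As $\hat P$ contains only the powers $s^{(3-5j)/2}$, it is the termwise primitive of $\hat g$. Differentiating \eqref{PI} twice gives $\hat g^{(4)}=-12(\hat g')^2-144s\hat g+72\hat g^3$. Consequently,
\begin{equation}\label{formal}
(\hat g')^2=-\frac1{30}\hat g^{(4)}-\frac{24}5\big(3\hat P-2s\hat g\big).
\end{equation}
Write $\hat g'=\sum\hat\beta_js^{-(5j+1)/2}$, where $\hat\beta_j=(1-5j)\alpha_j/2$. Then
$$
3\hat P-2s\hat g=\sum_{j\ge1}\frac{20j\,\hat\beta_j}{(5j-1)(5j-3)}\,s^{(3-5j)/2},
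$$
and the coefficient of $s^{-u-1}$ in \eqref{formal} is exactly \eqref{rec} for the numbers $\hat\beta_j$. Since $\hat\beta_0=1/\sqrt2$, we conclude that $\beta_j=\hat\beta_j$. Inserting this in \eqref{beta} gives \eqref{moments} and \eqref{rho}.

Finally, write $g=\sqrt{2s}+\mathcal Lk$, where $\mathcal L$ is the Laplace transform. The equality $g'=\mathcal L\rho$ is immediate, and we have just shown that
$$
k(l)=\sum_{j\ge1}\alpha_j\,\frac{l^{(5j-3)/2}}{\Gamma\left(\frac{5j-1}2\right)}.
$$
After division by $6s$, equation \eqref{PI} reads
$$
2\sqrt2\,s^{-1/2}\mathcal Lk+s^{-1}(\mathcal Lk)^2+\frac{1}{6s}\mathcal L[l^2k]-\frac{\sqrt2}{24}s^{-5/2}=0.
$$
The left-hand side is the Laplace transform of a sum of convolutions of $k$, $l^2k$ and powers of $l$. These convolutions can be computed term by term. Their sum vanishes because $\hat g$ is a formal solution.
\end{proof}

\section{Convex regression on a circle}\label{S.circle}
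Fix $L>0$ and consider admissible functions $D$ of period $L$. Such a function is given by its knots $0\le t_1<\ldots<t_n<L$ and the values $x_i=D(t_i)$. Let $l_i=t_i-t_{i-1}$, where $t_0=t_n-L$. Let $M$ be the Gram matrix in $L^2[0,L]$ of the periodic hat functions with these knots. Define a measure $\PP_L$ on periodic admissible functions by giving its part with $n$ knots the density
\begin{equation}\label{PL}
\det M\ \prod_{i=1}^n\frac{\rho(l_i)}{l_i}\ \exp\left\{-\frac12\int_0^LD^2(t)\,dt\right\}
\end{equation}
with respect to $\prod dt_i\,dx_i$. This measure is invariant under rotations of the circle.

We compare it with a discrete regression. Let $\eps=L/N$ and $\kappa=\eps^{5/2}$, and let $\xi$ be a standard normal vector indexed by $\ZZ_N$. Let $u$ be the Euclidean projection of $\xi$ on the polyhedron $\{u:\Delta u\ge-\kappa\}$. By the Kuhn--Tucker conditions, $u$ is the only point of the polyhedron for which there exists $v$ with
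\begin{equation}\label{KT}
\xi=u-\Delta v,\qquad v\ge0,\qquad v=0\text{ on }I:=\{j:\Delta u_j>-\kappa\}.
\end{equation}
The set $I$ is not empty, since $\sum\Delta u_j=0$. Hence $v$ is unique too.

Let $D_N$ be the $L$-periodic continuous function with $D_N(\eps j)=\eps^{-1/2}u_j$ for $j\in I$ and with $D_N''=-1$ between these points. Then $u_j=\eps^{1/2}D_N(\eps j)$ for all $j$. The jump of $D_N'$ at $\eps j$ equals $\eps^{-3/2}(\Delta u_j+\kappa)$. Thus $D_N$ is admissible, with set of knots $\eps I$.

\begin{lemma}\label{L.circle}
$\PP_L$ is a probability measure. As $N\to\infty$, the number of knots of $D_N$, their positions and the values at them converge jointly in distribution to those under $\PP_L$. Moreover, for every $n$,
\begin{equation}\label{fewknots}
\int_0^\infty\PP_L(n\text{ knots})\,dL<\infty.
\end{equation}
\end{lemma}
\begin{proof}
For a fixed $I$, the vector $\xi$ in \eqref{KT} is an affine function of $(u_j)_{j\in I}$ and $(v_j)_{j\notin I}$. Its Jacobian is given by Lemma \ref{L.jacobian}. Since $\Delta u=-\kappa$ wherever $v\ne0$,
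$$
|\xi|^2=|u|^2+|\Delta v|^2+2\kappa\sum_jv_j.
$$
So $u$ and $v$ are independent given $I$, and the law of $v$ is the normalised measure from \eqref{Z}. The joint law of $I$ and $(u_j)_{j\in I}$ is
\begin{equation}\label{face}
m_1\cdots m_n\det M_I\ \mathcal Z(I)\,e^{-|u|^2/2}\prod_{j\in I}du_j,
\end{equation}
restricted to those values for which $D_N$ is admissible.

It is convenient to change coordinates. For a periodic admissible function the jump of the derivative at $t_i$ is
$$
h_i=\frac{x_{i+1}-x_i}{l_{i+1}}-\frac{x_i-x_{i-1}}{l_i}+\frac{l_i+l_{i+1}}2,
$$
with cyclic indices, and $\sum h_i=L$. By the matrix-tree theorem the map $(x_1,\ldots,x_n)\mapsto(x_1,h_2,\ldots,h_n)$ has Jacobian $L/\prod l_i$. Admissibility means that $(h_2,\ldots,h_n)$ lies in a simplex which does not depend on the knots and has volume $L^{n-1}/(n-1)!$. In the new coordinates \eqref{PL} becomes
\begin{equation}\label{PL2}
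L^{-1}\det M\ \prod_i\rho(l_i)\ \exp\Big\{-\frac12\int_0^LD^2\Big\},
\end{equation}
while \eqref{face} becomes $\eps^n$ times
\begin{equation}\label{face2}
L^{-1}\det(\eps M_I)\ \Big(\eps^{-5n/2}\mathcal Z(I)\prod_i(\eps m_i)^2\Big)\exp\Big\{-\frac\eps2\sum_jD_N^2(\eps j)\Big\}.
\end{equation}

Spread each knot $\eps j$ uniformly over $[\eps j,\eps j+\eps)$. Then \eqref{face2} is a probability density on the same space as \eqref{PL2}. By \eqref{Zlim} it converges to \eqref{PL2} pointwise.

It remains to dominate it. Hadamard's inequality gives $\det(\eps M_I)\le L^n$. A periodic admissible function has slope at most $L$ in absolute value, so it stays within $L^2$ of $x_1$. The distances $l_i$ between the spread knots satisfy $l_i\le2\eps m_i$. By \eqref{Zbound}, the density \eqref{face2} is therefore at most
$$
C^nL^{n-1}\prod_il_i^{-1/2}\,\exp\big\{-L(|x_1|-L^2)_+^2/2\big\}.
$$
The integral of this function is at most $C_L^n/(n-1)!$, which is summable in $n$. Dominated convergence proves the first two claims.

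An elementary minimisation shows that
\begin{equation}\label{l5}
\int_0^l(x+pt-t^2/2)^2\,dt\ge\frac{l^5}{720}\quad\text{for all }x,p.
\end{equation}
One of the $n$ gaps has length at least $L/n$. We apply \eqref{l5} to one half of the exponent in \eqref{PL2} and the previous bounds to the other half. For $L\ge1$ this gives
$$
\PP_L(n\text{ knots})\le C_nL^{C_n}e^{-(L/n)^5/2880},
$$
and \eqref{fewknots} follows.
\end{proof}

The next lemma recovers the noise. For a point $t$ which is not a knot, let $l(t)$ be the length of the gap containing $t$. Let $J_\eta(t)$ be the closed interval obtained from this gap by removing a piece of length $\eta l(t)$ at each end.

\begin{lemma}\label{L.noise}
Let $L$ be a positive random variable. There exist processes $D$, $G$ and $W$ with the following properties. Given $L$, the law of $D$ is $\PP_L$, and $W$ is a two-sided Brownian motion on $[-L/2,L/2]$. The function $G$ is non-negative and continuously differentiable, vanishes at the knots of $D$, and satisfies
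\begin{equation}\label{G}
G'(t)-G'(0)=\int_0^tD(u)\,du-W(t).
\end{equation}
For every fixed $t$,
\begin{equation}\label{notouch}
\PP\Big(\min_{J_\eta(t)}G<\delta\,l(t)^{3/2}\Big)\le\EE\min\Big\{1,\frac{c(\eta,\delta)}{\Lambda(l(t)^{5/2})}\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
Take $\xi$ independent of $L$, and extend $\xi$ and $v$ periodically. Define $G_N$ and $W_N$ by linear interpolation from
$$
G_N(\eps j)=\eps^{3/2}v_j,\qquad W_N(0)=0,\qquad W_N(\eps j)-W_N(\eps j-\eps)=\eps^{1/2}\xi_j.
$$
By \eqref{KT},
$$
G_N'(\eps j+)-G_N'(0+)=\eps\sum_{i=1}^jD_N(\eps i)-W_N(\eps j),\qquad j\ge0.
$$
By Lemma \ref{L.circle} and Donsker's theorem, $L$, $W_N$ and the knots and values of $D_N$ converge jointly along a subsequence. We may assume that the convergence is almost sure. The two constants of integration in $G_N$ are fixed by periodicity and by $\min G_N=0$. Hence $G_N$ converges uniformly. The limit $G$ is non-negative, vanishes at the knots and satisfies \eqref{G}.

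Condition now on the knots of $D_N$, and consider the gap containing $t$. The probability that $v$ has there the property which defines $Q_m^{\eta,\delta}$ is a ratio. Its denominator is $\mathcal Z(I)$, and its numerator is the same integral with one factor $Q_m$ replaced by $Q_m^{\eta,\delta}$. By \eqref{Qtouch} and the proof of \eqref{Zlim0}, the upper limit of this ratio is at most $c(\eta,\delta)/\Lambda(l(t)^{5/2})$. Fatou's lemma gives \eqref{notouch}.
\end{proof}

\begin{remark*}
The fact that $\PP_L$ has mass one was not used in Section \ref{S.weight}, so it provides a check of the constants. By \eqref{moments}, $\EE A=\sqrt{2\pi}/48$ and $\EE A^2=7/2160$. Up to $O(L^{15/2})$ as $L\to0$, formula \eqref{PL2} then gives the probabilities
$$
1-\frac{\sqrt{2\pi}}{48}L^{5/2}+\frac{L^5}{1080},\qquad\frac{\sqrt{2\pi}}{48}L^{5/2}-\frac{L^5}{540},\qquad\frac{L^5}{1080}
$$
for one, two and three knots. Their sum is one.
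\end{remark*}

\section{Law of the invelope}\label{S.line}
\subsection{Transfer operator}
We begin with the determinant in \eqref{PL}.

\begin{lemma}\label{L.det}
For $n\ge3$,
$$
\left|\frac{\det M}{\tr T(l_1)\cdots T(l_n)}-1\right|\le2^{-n}.
$$
\end{lemma}
\begin{proof}
The non-zero entries of $M$ are $M_{ii}=(l_i+l_{i+1})/3$ and $M_{i-1,i}=M_{i,i-1}=l_i/6$, with cyclic indices. In the expansion of $\det M$ the two rotations contribute $-2\prod(-l_i/6)$. All other contributing permutations consist of fixed points and transpositions of neighbours.

Expand each diagonal entry by letting the knot choose its left gap (label 1) or its right gap (label 2). A transposition is counted as two knots choosing the gap between them. A gap of length $l$ then has weight $1$ if it is not chosen and $l/3$ if it is chosen once. If it is chosen twice, its weight is $l^2/9-l^2/36=l^2/12$. These are the entries of $T(l)$, and so
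$$
\det M=\tr T(l_1)\cdots T(l_n)-2\prod_i(-l_i/6).
$$
It remains to note that the trace is at least $2\prod(l_i/3)$.
\end{proof}

For $s\in\mathbb C$ put $K_s=\mathcal J\mathcal B_s$, where
\begin{align*}
\mathcal Jf(x,p)&=\int_p^\infty f(x,q)\,dq,\\
\mathcal B_sf(x,q)&=\int_0^\infty e^{-sl}\rho(l)\,e_l(x,q)\,T(l)f(\Phi_l(x,q))\,dl.
\end{align*}
Thus $K=K_0$. The map $f\mapsto e^pf$ identifies $\mathcal H$ with the unweighted space $L^2$. It turns $\mathcal J$ into the convolution with kernel $e^{p-q}{\rm 1}\{q>p\}$, so $\|\mathcal J\|\le1$. The flow $\Phi_l$ preserves area, and hence $f\mapsto f\circ\Phi_l$ has norm $e^l$ in $\mathcal H$. By \eqref{l5}, $e_l\le e^{-l^5/1440}$. It follows that $\mathcal B_s$ and $K_s$ are bounded and are entire in $s$ in operator norm. We write $\dot K_s=-\partial_sK_s$ for the operator with an additional factor $l$.

\begin{lemma}\label{L.spec}
The Hilbert--Schmidt norm of $K_s^5$ is bounded over $s\ge0$. For such $s$ the spectral radius $\lambda(s)$ of $K_s$ is positive and is an algebraically simple eigenvalue, with almost everywhere positive right and left eigenfunctions. All other eigenvalues have smaller modulus.
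\end{lemma}
\begin{proof}
For fixed $x$, the map $(q,l)\mapsto(x',p')=\Phi_l(x,q)$ has Jacobian $|q|$. It is at most two-to-one, because
\begin{equation}\label{branch}
q^2=p'^2+2(x'-x),\qquad l=q-p'.
\end{equation}
So $K_s$ is an integral operator.

Let $0<\delta\le1$. The part of $K_s$ with $l\le\delta$ has norm at most $C\int_0^\delta\rho\le C\sqrt\delta$. The part with $l>\delta$ and $|q|\le\delta$ has norm at most $C\|\mathcal J{\rm 1}\{|q|\le\delta\}\|\le C\sqrt\delta$. For the remaining part we use
$$
\iint e_l^2(x,q)\,dx\,dq=\pi\sqrt{12}\,l^{-2}e^{-l^5/720}.
$$
Its squared Hilbert--Schmidt norm is then at most
$$
\frac C\delta\int_\delta^\infty\rho^2(l)\,(1+l^4)\,e^{2l}\,l^{-2}e^{-l^5/720}\,dl\le C\delta^{-3}.
$$
Hence the $j$th singular value of $K_s$ does not exceed $C\delta^{1/2}+C\delta^{-3/2}j^{-1/2}$. With $\delta=j^{-1/4}$ this is $Cj^{-1/8}$. Thus $K_s$ is compact, and it is bounded in the Schatten class of order $10$ uniformly in $s\ge0$. The first claim follows.

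The kernel of $K_s^2$ is strictly positive. Indeed, fix $(x,p)$ and $(x',p')$. A first step with large $l$ leads from $(x,p)$ to an open set of points $(x_1,p_1)$ with $x_1<x'$ and $p_1<0$. From each of them the positive root in \eqref{branch} gives a step to $(x',p')$.

By Jentzsch's theorem \cite[Theorem V.6.6]{Sch74}, a compact integral operator with a strictly positive kernel has all the spectral properties listed in the lemma. We apply it to $K_s^2$. The properties pass to $K_s$, since this operator preserves positivity.
\end{proof}

Let $\Pi_s$ be the rank one spectral projection for $\lambda(s)$. Since $K_s^{10}$ is of trace class, for every bounded operator $B$ and $n\ge10$ we have
\begin{equation}\label{trace}
\tr(BK_s^n)=\lambda(s)^n\big(\tr(B\Pi_s)+O(\|B\|\vartheta^n)\big)
\end{equation}
with some $\vartheta=\vartheta(s)<1$. By perturbation theory for a simple isolated eigenvalue, $\lambda(s)$ and $\Pi_s$ are analytic in a complex neighbourhood of zero, and \eqref{trace} is uniform in small $s\ge0$. Also,
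\begin{equation}\label{deriv}
-\lambda'(0)=\tr(\dot K_0\Pi_0)>0.
\end{equation}

Let $F\ge0$ be a measurable function of $k$ consecutive gaps, that is, of their lengths and of the values at their ends. Assume that $F$ does not exceed the length of one specified gap. Denote by $K_{s,F}$ the operator obtained by inserting $F$ in the $k$-fold integral which defines $K_s^k$. It is bounded and depends continuously on $s$ in operator norm. For a periodic admissible function let $F_i$ be the value of $F$ on the $k$ gaps which follow $t_i$.

\begin{lemma}\label{L.trace}
For $s\ge0$ and $n\ge k+10$,
\begin{equation}\label{palm}
\int_0^\infty e^{-sL}\,\EE_L\Big[\frac1L\sum_{i=1}^nF_i;\ n\text{ knots}\Big]dL=\big(1+O(2^{-n})\big)\tr\big(K_{s,F}K_s^{n-k}\big).
\end{equation}
Moreover, $\lambda(0)=1$.
\end{lemma}
\begin{proof}
A configuration with a marked knot is given by the position of this knot, the lengths $l_1,\ldots,l_{n-1}$ and the $n$ values. Integration over the position cancels the factor $1/L$, and integration over $L$ becomes integration over $l_n$. So the left-hand side is the integral of $Fe^{-s\sum l_i}$ times \eqref{PL} with respect to $\prod dl_i\,dx_i$, over all admissible configurations.

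The operator on the right is a product of two Hilbert--Schmidt operators. Its trace is therefore the cyclic integral of $n$ kernels over the states $(x_i,p_i)$. For fixed values $x_i$ substitute
$$
p_i=\frac{x_i-x_{i-1}}{l_i}-\frac{l_i}2,\qquad|dp_i|=\frac{|q_i|}{l_i}\,dl_i,\qquad q_i=p_i+l_i.
$$
This accounts for the branches in \eqref{branch}, and $|q_i|$ cancels the Jacobian in the kernel. The $i$th kernel becomes
$$
{\rm 1}\{q_i>p_{i-1}\}\,e^{-sl_i}\,\frac{\rho(l_i)}{l_i}\,e_{l_i}(x_{i-1},q_i)\,T(l_i)\,dl_i.
$$
Now \eqref{palm} follows from Lemma \ref{L.det}.

Take $k=1$ and let $F$ be the length of the gap. Then $\sum F_i=L$, and \eqref{trace} gives, as $n\to\infty$,
$$
\int_0^\infty e^{-sL}\,\PP_L(n\text{ knots})\,dL\sim\tr(\dot K_s\Pi_s)\,\lambda(s)^{n-1},\qquad\tr(\dot K_s\Pi_s)>0.
$$
For $s>0$ the left-hand sides add up to $1/s$. Hence $\lambda(s)<1$, and so $\lambda(0)\le1$. For $s=0$ each of them is finite by \eqref{fewknots}, while their sum is infinite. Hence $\lambda(0)\ge1$.
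\end{proof}

Lemmas \ref{L.spec} and \ref{L.trace} prove part (i) of Theorem \ref{T.main}.

The left eigenfunction is found by time reversal. Put
$$
\langle f,h\rangle=\iint f^\top h\,dx\,dp,\qquad Rf(x,p)=\Sigma f(x,-p).
$$
The involution $R$ maps $\mathcal H$ onto its dual with respect to this pairing. If $\Phi_l(x,q)=(x',p')$, then $\Phi_l(x',-p')=(x,-q)$ and $e_l(x',-p')=e_l(x,q)$. Also $T(l)^\top=\Sigma T(l)\Sigma$. Consequently the transposed operators are $\mathcal B_0^\top=R\mathcal B_0R$ and $\mathcal J^\top=R\mathcal JR$. Setting $\Psi^*:=R\mathcal B_0\Psi$, we obtain
\begin{equation}\label{left}
K^\top\Psi^*=\Psi^*,\qquad\mathcal J^\top\Psi^*=R\Psi,\qquad\mathcal N=\langle\Psi^*,\dot K_0\Psi\rangle\in(0,\infty).
\end{equation}
In particular, $\tr(B\Pi_0)=\langle\Psi^*,B\Psi\rangle/\langle\Psi^*,\Psi\rangle$.

\subsection{Passage to the line}
\begin{proof}[Proof of parts {\rm (ii)} and {\rm (iii)} of Theorem \ref{T.main}]
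Let $L$ be exponential with parameter $s$, and let $D_s$, $G_s$, $W_s$ be the processes from Lemma \ref{L.noise}. We first find the limit of $D_s$ as $s\downarrow0$.

Let $f$ be a measurable function with values in $[0,1]$ of the $j+1$ nearest knots on each side of the origin and of the values at them. These knots bound $k=2j+1$ gaps. Let $F$ be the integral of $f$ over all positions of the origin in the middle gap. By rotation invariance, $\EE_Lf=\EE_L[L^{-1}\sum F_i]$, and the same is true for each fixed number of knots. By \eqref{fewknots}, the configurations with fewer than $k+10$ knots have probability $O(s)$. Thus \eqref{trace} and \eqref{palm} give
$$
\EE f(D_s)=s\sum_{n\ge k+10}\lambda(s)^{n-k}\tr(K_{s,F}\Pi_s)+O(s).
$$
Using $\lambda(0)=1$, \eqref{deriv} and \eqref{left}, we conclude that
\begin{equation}\label{limit}
\EE f(D_s)\to\frac{\tr(K_{0,F}\Pi_0)}{-\lambda'(0)}=\frac1{\mathcal N}\langle\Psi^*,K_{0,F}\Psi\rangle.
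\end{equation}
For $f=1$ the limit equals one, so no mass is lost.

In the last expression we move the first factor $\mathcal J$ to the left by means of \eqref{left}. We then replace each initial slope $q_i$ by the end value $x_i$, using $dq_i=dx_i/l_i$. The result is the integral of $f$ against the density \eqref{main} with $n=k$, restricted to $t_j<0<t_{j+1}$.

These limit laws are consistent in $j$, and they define a two-sided sequence of knots and values. Let us check that the knots do not accumulate. Consider \eqref{main} as a measure on the lengths and values only. Since $K\Psi=\Psi$ and $K^\top\Psi^*=\Psi^*$, these measures are consistent under removal of the first or of the last gap. They have finite mass
$$
\nu:=\langle\Psi^*,\Psi\rangle/\mathcal N.
$$
After normalisation they define a stationary sequence of gaps, whose law we denote by $\PP^0$. The sums of a stationary positive sequence diverge almost surely in both directions. The law of the gaps in \eqref{limit} is $\PP^0$ biased by the length of the middle gap, so it has the same property.

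We have thus obtained an admissible random function $\tilde D$ on $\RR$, and $D_s\Rightarrow\tilde D$ locally uniformly, jointly with the knots. The process $\tilde D$ is stationary, because every $D_s$ is. Hence the mean measure of its blocks of consecutive knots is translation invariant. For odd $n$ it is therefore given by \eqref{main} everywhere. Integrating out the last knot gives \eqref{main} for even $n$.

It remains to identify $\tilde D$. Since $L\to\infty$ in probability, $W_s$ converges weakly to a two-sided Brownian motion. Along a subsequence we have joint convergence to a pair $(\tilde D,W)$, and we may assume that it is almost sure. The function $G_s$ is non-negative and vanishes at the first positive knot, so its derivative vanishes there too. Together with \eqref{G} this shows that $G_s$ converges locally uniformly. The limit $G$ is non-negative, vanishes at all knots of $\tilde D$, and satisfies \eqref{G} with $\tilde D$ and $W$.

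Build $Y$ from this $W$ and put $\tilde H=Y+G$. Then $\tilde H\ge Y$ and $\tilde H''(t)=\tilde D(t)+t^2/2$. This function is convex and piecewise linear. Its slope changes only at the knots, where $\tilde H=Y$. So $\tilde H$ satisfies \eqref{invelope}. By uniqueness it is the invelope of $Y$, and $\tilde D=D$.

Finally, $\Lambda$ is continuous and positive, and the inequality inside the probability in \eqref{notouch} is strict. Hence \eqref{notouch} remains valid in the limit. Let $\delta\to0$ and then $\eta\to0$. We see that almost surely $G>0$ on the open gap containing $t$, simultaneously for all rational $t$. Thus the zeros of $H-Y$ are exactly the knots.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.density}]
Take $n=1$ in \eqref{main}, with $t_0=-a$ and $t_1=b$. The map $(D(0),D'(0))\mapsto(x_0,x_1)$ has Jacobian $a+b$, which cancels the denominator $l_1$. This proves (i).

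Number the knots so that $t_0<0<t_1$. By \eqref{main},
$$
\EE e^{-s(t_{n+1}-t_1)}=\frac{\langle\Psi^*,\dot K_0K_s^n\Psi\rangle}{\mathcal N},\qquad
\EE^0e^{-s(l_1+\ldots+l_n)}=\frac{\langle\Psi^*,K_s^n\Psi\rangle}{\langle\Psi^*,\Psi\rangle}.
$$
Uniformly in a complex neighbourhood of zero, each of these has the form $a(s)\lambda(s)^n(1+O(\vartheta^n))$, where $a$ is analytic and $a(0)=1$. Put $\sigma_0^2=(\log\lambda)''(0)$ and note that $-\lambda'(0)=1/\nu$. The first formula, with $s=iu/\sqrt n$, shows that $(t_n-n/\nu)/\sqrt n\Rightarrow N(0,\sigma_0^2)$. The second shows that $l_1+\ldots+l_n$ has variance $\sigma_0^2n+O(1)$ under $\PP^0$.

To see that $\sigma_0>0$, let $y_i$ be the triple formed by the value, the left slope and the label at the $i$th knot. By \eqref{kernel}, the sums $l_{2i-1}+l_{2i}$ are conditionally independent given $y_0,y_2,y_4,\ldots$. Therefore
$$
\sigma_0^2\ge\tfrac12\,\EE^0\operatorname{Var}(l_1+l_2\mid y_0,y_2).
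$$
Given $y_0$, the vector $(q_1,l_1,q_2,l_2)$ has a density. Its map to $(x_2,p_2,l_1+l_2)$ has rank three, as one sees by varying $q_1$, $q_2$ and $l_1$. So $l_1+l_2$ has a conditional density given $y_0$ and $y_2$, and $\sigma_0>0$.

Since $\{n(t)\ge n\}=\{t_n\le t\}$, statement (ii) holds with $\sigma^2=\nu^3\sigma_0^2$.
\end{proof}

\end{document}
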